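\documentclass[11pt,reqno]{amsart}

\newtheorem{thm}{THEOREM}
\newtheorem{lem}{LEMMA}
\theoremstyle{definition}
\newtheorem{rem}{REMARK}

\newcommand{\infspec}{{\rm inf\ spec\ }}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Q}{{\mathcal Q}}
\newcommand{\V}{{\mathcal V}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\Tt}{{\mathcal T}}
\newcommand{\al}{\alpha}
\newcommand{\as}{\sqrt{\alpha}}
\newcommand{\la}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Enhanced binding and divergence of the mass]{Enhanced binding and divergence of the
effective mass for the electron with spin in non-relativistic QED}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider an electron with spin, described by the Pauli-Fierz Hamiltonian
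with an arbitrary fixed coupling constant $\al>0$. We prove that its effective
mass grows at least like a positive power of the ultraviolet cutoff $\la$.
We also prove that every attractive potential, however weak, binds the electron
once $\la$ is large, and that the binding energy of hydrogen diverges with $\la$.
The proof uses no perturbation theory, no dipole approximation and no infrared cutoff.
\end{abstract}

\maketitle

\section{INTRODUCTION}

An electron cannot be separated from the radiation field, and the photons
which travel with it add to its inertia. A potential well that is too shallow
for the bare particle may therefore bind the dressed one. This enhanced binding
was proved by Hiroshima and Spohn \cite{HS1} in the dipole approximation at large
coupling, and by Hainzl, Vougalter, and Vugalter \cite{HVV} for the full spinless
Pauli-Fierz operator at small coupling. Spin was included in \cite{CVV,CH}, and
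the shift of the binding threshold was estimated in \cite{BV,BLV}. K\"onenberg and
Matte \cite{KM} showed that the threshold is lowered for all values of the
coupling constant $\al$ and of the ultraviolet cutoff $\la$.

These results leave open how large the effect is in the regime of physical
interest, where $\al$ is fixed and $\la\to\infty$. One expects the electron to
become infinitely heavy, so that any well binds it. This expectation is the
reason for mass renormalization \cite{LL2,Sp}. Perturbation theory cannot confirm
it. The first order correction to the mass is proportional to $\al\log\la$, which
suggests a power law, but the next order does not fit that pattern \cite{HS2,HI}.
Rigorous expansions such as \cite{BCFS} require $\al$ to be small depending on $\la$.

For a spinless particle much is known beyond perturbation theory. Lieb and Loss
\cite{LL1} bounded the self-energy by $\la^{12/7}$ with product states, in which
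the particle is trapped in a region of squeezed field. Bach and Hach \cite{BH}
found the asymptotics among such states, and recently Futakuchi \cite{Fu1}
determined the leading term of the true self-energy. The companion paper
\cite{Fu2} concerns lower bounds on the effective mass and the breakdown of mass
renormalization. The electron with spin behaves differently. Its self-energy is at
most of order $\la^{3/2}$ \cite{LL1}, so these product states do not describe it,
and its path integral has no positive weight. To our knowledge it was not known,
for any $\al>0$, whether its effective mass or its binding energy diverges.

We prove that both do, at least like a power of $\la$, for every $\al>0$.

Our approach needs no description of the ground state. By Gauss' law a moving
charge leaves a string of electric flux behind. A nearly straight string stands
out against the vacuum fluctuations, and a state of low energy has too few photons
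to conceal it. To stay hidden the string must be crooked on many length scales,
which makes it longer than the distance travelled by a power of $\la$. We use this
to construct an observable which is close to the position of the electron but
hardly responds to its motion. Localizing this observable costs almost no energy.

Correcting the position by a function of the environment is a classical idea in
the theory of diffusion \cite{KV}, and a trial state in the same spirit gives the
divergence of the polaron mass \cite{LS}. The detection of a path in Gaussian
noise was studied in \cite{ACHZ}. That a curve with few straight runs is long is a
principle of Aizenman and Burchard \cite{AB}. We need a version for currents, in
which different parts of the curve may cancel, and prove it in the Appendix.

\section{MAIN RESULTS}

We use the units of \cite{HVV}, in which $\hbar=c=1$ and the bare mass is $1/2$.
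The self-energy operator is
\begin{equation}\label{T}
T=(p+\as A(x))^2+\frac g2\as\,\sigma\cdot B(x)+H_f
\end{equation}
on $L^2(\R^3;\C^2)\otimes\F$, where $\F$ is the photon Fock space, $p=-i\nabla_x$,
$B={\rm curl}\,A$, and
\begin{gather*}
A(x)=\sum_{\lambda=1,2}\int\frac{\chi(|k|)}{2\pi|k|^{1/2}}\,\eps_\lambda(k)
\big[a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\big]dk,\\
H_f=\sum_{\lambda=1,2}\int|k|\,a^*_\lambda(k)a_\lambda(k)\,dk .
\end{gather*}
The $\eps_\lambda(k)$ are real orthonormal polarization vectors perpendicular to $k$.
The cutoff is any measurable function with $0\le\chi\le1$, $\chi(|k|)=1$ for
$|k|\le\la/2$, and $\chi(|k|)=0$ for $|k|>\la$. We assume $0\le g\le2$. The electron
corresponds to $g=2$.

Since $A(x)$ and $B(x)$ are bounded relative to $(H_f+1)^{1/2}$, the quadratic form
$T[\Psi]$ of (\ref{T}) is closed on the form domain $\Q$ of $p^2+H_f$. With
$v=p+\as A(x)$ we have $T=(1-\frac g2)v^2+\frac g2(\sigma\cdot v)^2+H_f$, and hence
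\begin{equation}\label{pos}
T\ge H_f .
\end{equation}

The operator $T$ commutes with the total momentum $\mathbf P=p+P_f$, where $P_f$ is
the field momentum, and so decomposes into fibers $T_P$. Let
$$E(P)=\infspec T_P,\qquad \Sigma=\infspec T=\inf_PE(P).$$
The function $E$ is rotation invariant. It tends to infinity with $|P|$, because
$|\mathbf P|\le|p|+H_f$ is form bounded by $T$. It also obeys the standard bound
\begin{equation}\label{lip}
|E(P)-E(P')|\le|P-P'|,
\end{equation}
which follows by adding to a trial state one photon whose momentum concentrates at
$\pm(P-P')$; see \cite{Sp,LMS}. The effective mass is defined by
$E(P)=E(0)+P^2/2m_{\rm eff}+o(P^2)$, whenever this expansion holds.

\begin{thm}[Divergence of the effective mass]\label{mass}
There is a universal constant $c>0$ with the following property. Let $\al>0$ and
$\delta=c\min\{\al,1\}^4$. Then there is a $\la_0(\al)$ such that for $\la\ge\la_0(\al)$
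\begin{equation}\label{conc}
E(P+q)+E(P-q)-2E(P)\le2\la^{-\delta}|q|^2
\end{equation}
for all $q\in\R^3$ and all $P$ with $E(P)\le E(0)+\la$. In particular
\begin{equation}\label{E0}
E(P)\le E(0)+\la^{-\delta}|P|^2\qquad\text{for all }P\in\R^3,
\end{equation}
so that $1/2m_{\rm eff}\le\la^{-\delta}$.
\end{thm}

\begin{rem}
We assume neither that $E$ is differentiable nor that its minimum is at $P=0$.
The bound (\ref{conc}) applies at every minimum of $E$ and, by (\ref{lip}), at every
$|P|\le\la$. For a bare mass $m$, scaling turns the result into
$m_{\rm eff}\ge m(\la/2m)^\delta$ for large $\la/m$. Thus the physical mass cannot be kept
finite as $\la\to\infty$ unless the bare mass is renormalized to zero.
\end{rem}

The second theorem shows that the electron is correspondingly heavy in an external
potential. For real $V\in L^{3/2}(\R^3)+L^\infty(\R^3)$ put
$$e(V)=\infspec\big(T+V(x)\big)-\Sigma .$$
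The binding energy is $-e(V)$. For the potentials in (a) and (c) below, Griesemer,
Lieb, and Loss \cite{GLL} proved that $T+V$ has a ground state if $e(V)<0$.

\begin{thm}[Enhanced binding]\label{bind}
Let $\al>0$, and let $\delta$ and $\la\ge\la_0(\al)$ be as in Theorem \ref{mass}. For every
real $V\in L^{3/2}+L^\infty$ and every real $\varphi\in C_0^\infty(\R^3)$ with $\|\varphi\|_2=1$,
\begin{equation}\label{var}
e(V)\le\la^{-\delta}\|\nabla\varphi\|_2^2+\sup_{|y|\le4\la^{-1/20}}\int V(x)\varphi(x+y)^2dx .
\end{equation}
Consequently the following holds at every fixed $\al>0$.
\begin{enumerate}
\item[(a)] Let $V\le0$ be continuous, compactly supported and not identically zero.
There is a constant $C_V$ such that, for large $\la$, the operator $T+\beta V$ has a
ground state for all $\beta\ge C_V\la^{-\delta}$.
\item[(b)] If $V$ is bounded and continuous, then $e(V)\to\inf V$ as $\la\to\infty$.
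\item[(c)] If $V(x)=-Z/|x|$ with $Z>0$, then $-e(V)\ge\frac15Z^2\la^\delta$ for large $\la$.
\end{enumerate}
\end{thm}

\begin{rem}
By (a) the binding threshold tends to zero, and by (b) the electron behaves in the
limit like a classical particle at the bottom of the well. The exponent $\delta$ is
small and we do not expect it to be optimal. We prove no upper bound on the mass.
The case $g=0$ is included, but there we claim no improvement on \cite{Fu1,Fu2}.
\end{rem}

\section{Proof of theorem \ref{mass}}

We denote universal positive constants by $C$ and $c$, and constants depending only on
$\al$ by $C_\al$. We write $\phi(h)=a(h)+a^*(h)$, where
$a^*(h)=\sum_\lambda\int h(k,\lambda)a^*_\lambda(k)dk$.

\subsection{A priori bound on the field energy}

All we need to know about the self-energy is that it is smaller than $\la^2$ by a power.
The following is a crude version of the upper bound in \cite{LL1}.

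\begin{lem}\label{self}
For $\la\ge1$ we have $E(0)\le C_\al\la^{9/5}$.
\end{lem}

\begin{proof}
Let $\mathfrak h$ be the real space of one-photon functions $\eps_\lambda(k)\cdot F(k)$ with
$F(-k)=\overline{F(k)}$. The scalar product is real on $\mathfrak h$. We have
$A_j(x)=\phi(G_{x,j})$ with $G_{x,j}\in\mathfrak h$ and $\|G_{x,j}\|\le\la$.

Let $\kappa\le\la$. In $G_{x,j}$ replace $e^{-ik\cdot x}$ by $e^{-i[k]\cdot x}$, where $[k]$ is
the point of $\kappa\Z^3$ nearest to $k$. This changes $G_{x,j}$ by at most $C\kappa|x|\la$ in
norm. The new functions span a subspace $\mathfrak s\subset\mathfrak h$ of dimension at most
$C(\la/\kappa)^3$, whose elements are supported in $|k|\le\la$.

Let $\Omega$ be the centered squeezed state in which the variance of $\phi(h)$,
$h\in\mathfrak s$, is reduced by a factor $\theta\le1$. Each squeezed mode contains
$(\theta+\theta^{-1}-2)/4$ photons on average. In this state $A$ and $B$ have mean zero,
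$\langle H_f\rangle\le\la\theta^{-1}\dim\mathfrak s$, and
$$\langle\phi(h)^2\rangle\le\theta\|h\|^2+\dist(h,\mathfrak s)^2\qquad(h\in\mathfrak h).$$
Let $\Psi$ be the product of $\Omega$ and an electron function localized in $|x|\le\rho$. Then
$$T[\Psi]\le C\rho^{-2}+C\al\la^2(\theta+\kappa^2\rho^2)+C\la\theta^{-1}(\la/\kappa)^3 .$$
The choice $\theta=\la^{-1/5}$, $\rho=\la^{-9/10}$, $\kappa=\la^{4/5}$ gives
$T[\Psi]\le C_\al\la^{9/5}$. Finally (\ref{lip}) implies
$E(0)\le T[\Psi]+(\Psi,(|p|+H_f)\Psi)\le C_\al\la^{9/5}$.
\end{proof}

We call $\Psi\in\Q$ a \emph{low energy state} if $\|\Psi\|=1$ and $T[\Psi]\le E(0)+\la+1$.
By (\ref{pos}) such a state satisfies
\begin{equation}\label{apri}
(\Psi,H_f\Psi)\le C_\al\la^{9/5}.
\end{equation}

\subsection{Functions of the electric field}

Let $\V$ be the space of divergence free fields $f\in L^2(\R^3;\R^3)$ whose (unitary)
Fourier transform is supported in $|k|\le\la/2$. For $f\in\V$ put
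$$\Pi(f)=\phi(h_f),\qquad h_f(k,\lambda)=i(8\pi)^{-1/2}|k|^{1/2}\eps_\lambda(k)\cdot\hat f(k).$$
Up to a constant factor this is the transverse electric field tested with $f$. The
operators $\Pi(f)$ commute with each other, and
\begin{equation}\label{ccr}
[A(x),\Pi(f)]=if(x).
\end{equation}
Moreover
\begin{equation}\label{norms}
\big\||k|^{1/2}h_f\big\|^2=\frac{\|\nabla f\|_2^2}{8\pi},\qquad
\big\||k|^{-1/2}h_f\big\|^2=\frac{\|f\|_2^2}{8\pi},\qquad
\|h_f\|^2\le\|f\|_2\|\nabla f\|_2 .
\end{equation}

A \emph{configuration} is a pair $z=(x,\xi)$, where $x\in\R^3$ and $\xi$ is a real linear
functional on $\V$. We consider real functions $Y(x,\xi)$ which, for $x$ in any bounded
set, are Lipschitz functions of $x$ and of finitely many variables
$\xi_j=\xi(f_j)$, $j=1,\dots,n$, with linearly independent $f_j\in\V$. Substituting
$\Pi(f_j)$ for $\xi_j$ turns $Y$ into a self-adjoint operator. We can write
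$\F\cong L^2(\R^n)\otimes\F'$ in such a way that the $\Pi(f_j)$ are the coordinates of $\R^n$.
Hence functions of $(x,\xi_1,\dots,\xi_n)$ defined almost everywhere are well defined
operators. Put
\begin{equation}\label{defD}
f_Y=\sum_j\frac{\partial Y}{\partial\xi_j}f_j\in\V,\qquad
\D(Y)=\big|\nabla_xY-\as f_Y(x)\big|^2+\frac1{8\pi}\|\nabla f_Y\|_2^2 .
\end{equation}
We call $Y$ \emph{admissible} if $\D(Y)$ is bounded.

\begin{lem}\label{ims}
If $Y$ is admissible and $\Psi\in\Q$, then $e^{\pm iY}\Psi\in\Q$ and
\begin{equation}\label{imsf}
T[e^{iY}\Psi]+T[e^{-iY}\Psi]=2T[\Psi]+2(\Psi,\D(Y)\Psi).
\end{equation}
\end{lem}

\begin{proof}
Let $\Psi$ have compact support in $x$. For smooth $Y$, (\ref{ccr}) gives
\begin{align*}
e^{-iY}v\,e^{iY}&=v+\nabla_xY-\as f_Y(x),\\
e^{-iY}B(x)e^{iY}&=B(x)-({\rm curl}\,f_Y)(x),\\
e^{-iY}a_\lambda(k)e^{iY}&=a_\lambda(k)+ih_{f_Y}(k,\lambda).
\end{align*}
The terms linear in $Y$ cancel on the left side of (\ref{imsf}). By (\ref{norms}) the
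quadratic terms add up to $2\D(Y)$. For Lipschitz $Y$ we mollify and use that the form
is closed. Since $T\ge0$ and $\D(Y)$ is bounded, (\ref{imsf}) shows that $e^{\pm iY}$ is
bounded in the form norm. The identity therefore extends to all of $\Q$.
\end{proof}

The spin term has dropped out of $\D(Y)$. This is the reason for using functions of
the electric field only.

The next lemma says that a state with little field energy has roughly the same large
deviations as the vacuum. The smoothed maximum in the proof is a familiar device for
Gaussian processes; see \cite{Ch}.

\begin{lem}\label{gauss}
Let $f_1,\dots,f_N\in\V$ satisfy $\|h_{f_j}\|\le s$ and $\||k|^{-1/2}h_{f_j}\|\le t$. If
$\tau\ge4s\sqrt{\log2N}$, then for all $\psi\in\C^2\otimes\F$ of finite field energy
$$\big\|{\bf 1}\{\max_j|\Pi(f_j)|>\tau\}\psi\big\|^2
\le C\tau^{-2}\big(t^2\|H_f^{1/2}\psi\|^2+s^2\|\psi\|^2\big).$$
\end{lem}

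\begin{proof}
We add the fields $-f_j$ to the list and write $\xi_j=\Pi(f_j)$, $h_j=h_{f_j}$ for
$j\le2N$. With $\beta=s^{-1}\sqrt{\log2N}$ put
$$u=\beta^{-1}\log\sum_je^{\beta\xi_j},\qquad u_j=\frac{\partial u}{\partial\xi_j},\qquad
\theta=(u-\tau/2)_+ .$$
The $u_j$ are positive and sum to one, $u\ge\max_j\xi_j$, and
$\sum_ju_j\xi_j\ge u-\beta^{-1}\log2N$. By density we may assume that $\psi$ has finitely
many photons. Commuting annihilation operators to the right gives
\begin{multline}\label{ibp}
\sum_j(\psi,\theta u_j\xi_j\psi)=2\Re\sum_j(\theta u_j\psi,a(h_j)\psi)\\
+\sum_{j,l}(h_j,h_l)\Big(\psi,\frac{\partial(\theta u_j)}{\partial\xi_l}\psi\Big).
\end{multline}
The left side is at least $\|\theta\psi\|^2+(\tau/2-\beta^{-1}\log2N)(\psi,\theta\psi)$. At each
value of $\xi$ the function $\sum_ju_jh_j$ is a convex combination of the $h_j$. Hence
Schwarz's inequality in $k$ bounds the first term on the right by
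$2t\|\theta\psi\|\|H_f^{1/2}\psi\|$. Since
$$\frac{\partial(\theta u_j)}{\partial\xi_l}
={\bf 1}\{\theta>0\}u_ju_l+\beta\theta(u_j\delta_{jl}-u_ju_l),$$
the second term is at most $s^2\|\psi\|^2+\beta s^2(\psi,\theta\psi)$.

By assumption $\tau/2\ge\beta^{-1}\log2N+\beta s^2$. It follows that
$\|\theta\psi\|^2\le4t^2\|H_f^{1/2}\psi\|^2+2s^2\|\psi\|^2$. As $\theta\ge\tau/2$ wherever
$\max_j\xi_j>\tau$, this proves the lemma.
\end{proof}

\subsection{Typical configurations}

For an oriented polygonal curve $\gamma$ let $|\gamma|$ be its length and
$J_\gamma(f)=\int_\gamma f\cdot dl$. The first term of $\D(Y)$ measures the change of $Y$ when
the electron moves along $\gamma$ and, at the same time, $\xi$ changes to $\xi-\as J_\gamma$.
This is the string of flux mentioned in the Introduction. The metric associated
with $\D$ is therefore
\begin{equation}\label{metric}
d\big((x,\xi),(x',\xi')\big)=\inf_\gamma\Big\{|\gamma|+\big\|\xi'-\xi+\as J_\gamma\big\|_*\Big\}
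\in[0,\infty].
\end{equation}
Here $\gamma$ runs from $x$ to $x'$, and
$\|\zeta\|_*=\sup\{|\zeta(f)|:f\in\V,\ \|\nabla f\|_2^2\le8\pi\}$. The triangle inequality
follows by joining curves.

From now on
$$\ell=\la^{-1/20},$$
and a \emph{dyadic} number is an integer power of $2$. The following geometric fact is
proved in the Appendix. It says that every curve which is not too long can be detected
by a member of a small family of test fields.

\begin{lem}\label{curve}
There are universal constants $C$ and $0<c\le10^{-3}$ with the following property. Let
$0<\eps\le1$, $\delta=c\eps^4$, $M=\la^\delta$, and let $\la$ be large depending on $\eps$. For all
dyadic numbers
\begin{equation}\label{range}
r\in[\la^{-49/50},\la^{-19/20}],\qquad w\in[\ell/M,1]
\end{equation}
there is a set $\Tt(r,w)$ of compactly supported Lipschitz vector fields on $\R^3$ such that:
\begin{enumerate}
\item[(i)] each $f\in\Tt(r,w)$ satisfies $|f|\le C$ and $|\nabla f|\le C/r$, and its support
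has volume at most $Cwr^2$;
\item[(ii)] $\Tt(r,w)$ has at most $e^{\eps w/r}$ elements;
\item[(iii)] if a polygonal curve $\gamma$ starts in $[-1,1]^3$, has length at most $2M\ell$,
and its end points are at distance at least $\ell$, then $J_\gamma(f)\ge w/2$ for some
$r,w$ and some $f\in\Tt(r,w)$.
\end{enumerate}
\end{lem}

We apply Lemma \ref{curve} with $\eps=c_0\min\{\al,1\}$, where the universal constant $c_0$
will be fixed in a moment. This defines $\delta$ and $M$.

First we move the test fields into $\V$. Fix a real Schwartz function $\varrho$ with
$\int\varrho=1$ whose Fourier transform is supported in $|k|\le1/2$, and put
$\varrho_\la=\la^3\varrho(\la\,\cdot)$. For $f\in\Tt(r,w)$ let $f^\sharp\in\V$ be the divergence
free part of $\varrho_\la*f$. By (i),
\begin{equation}\label{sharp}
\|f^\sharp\|_2^2\le Cwr^2,\qquad\|\nabla f^\sharp\|_2^2\le Cw .
\end{equation}
We have $\|\varrho_\la*f-f\|_\infty\le C/(r\la)$. Also $\varrho_\la*f-f^\sharp$ is the gradient of
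$\Delta^{-1}{\rm div}(\varrho_\la*f)$, a function bounded by
$C\|f\|_\infty^{2/3}\|f\|_1^{1/3}$. For $\gamma$ and $f$ as in (iii) and large $\la$ it follows
from (\ref{range}) that
\begin{equation}\label{signal}
J_\gamma(f^\sharp)\ge\frac w2-\frac{CM\ell}{r\la}-C(wr^2)^{1/3}\ge\frac w3 .
\end{equation}

We call a configuration $(x,\xi)$ \emph{typical} if
\begin{equation}\label{typ}
\big|\xi\big(f^\sharp(\cdot-y)\big)\big|\le\frac{\as\,w}{20}
\end{equation}
for all $r,w$, all $f\in\Tt(r,w)$, and all $y\in\Z^3$ with $|y-x|_\infty\le2$.

\begin{lem}\label{typical}
For $\la$ large depending on $\al$ the following holds.
\begin{enumerate}
\item[(a)] In every low energy state the configuration is typical with probability at
least $1-M^{-2}$.
\item[(b)] If $z=(x,\xi)$ and $z'=(x',\xi')$ are typical and $d(z,z')<2M\ell$, then
$|x-x'|<\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Fix $x,y,r,w$ and apply Lemma \ref{gauss} to the vector $\Psi(x)$ and the fields
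$f^\sharp(\cdot-y)$. By (\ref{norms}) and (\ref{sharp}) we can take $s^2=Cwr$ and $t^2=Cwr^2$.
By (ii), $\log2N\le2\eps w/r$. Thus $\tau=\as\,w/20$ is allowed as soon as $\al\ge C\eps$.
We fix $c_0$ so that this holds.

There are at most $C\log^2\la$ choices of $y,r,w$ for each $x$. Summing over them,
integrating over $x$, and using (\ref{apri}), we find that the probability of an
atypical configuration is at most
$$C_\al\log^2\la\ \max_{r,w}\frac{r^2\la^{9/5}+r}w
\le C_\al\log^2\la\ M\la^{-1/20}\le M^{-2}.$$

(b) Suppose $|x-x'|\ge\ell$. Choose $\gamma$ from $x$ to $x'$ such that
$\zeta=\xi'-\xi+\as J_\gamma$ satisfies $|\gamma|+\|\zeta\|_*<2M\ell$. Let $y$ be a point of $\Z^3$
nearest to $x$. Then also $|y-x'|_\infty\le2$. By (\ref{signal}), applied to $\gamma-y$, there
is a test field $F=f^\sharp(\cdot-y)$ with $J_\gamma(F)\ge w/3$. Hence, by (\ref{typ}) and
(\ref{sharp}),
$$\frac{\as\,w}3\le|\xi(F)|+|\xi'(F)|+|\zeta(F)|\le\frac{\as\,w}{10}+CM\ell\sqrt w .$$
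This is impossible for large $\la$, because $M\ell/\sqrt w\le M^{3/2}\ell^{1/2}\to0$.
\end{proof}

\subsection{The position of the dressed electron}

\begin{lem}\label{posi}
For $\la\ge\la_0(\al)$ there are admissible functions $Y=(Y_1,Y_2,Y_3)$ such that
$|Y-x|\le4\ell$,
\begin{equation}\label{cov}
e^{iy\cdot\mathbf P}\,Y\,e^{-iy\cdot\mathbf P}=Y+y\qquad(y\in\Z^3),
\end{equation}
and, for every low energy state $\Psi$ and every $q\in\R^3$,
\begin{equation}\label{small}
(\Psi,\D(q\cdot Y)\Psi)\le\la^{-\delta}|q|^2 .
\end{equation}
\end{lem}

\begin{proof}
For $z=(x,\xi)$ define
\begin{equation}\label{defY}
Y_i(z)=\min\Big\{x_i,\ \inf_{z'\ {\rm typical}}
\Big[\max\{x_i',x_i-2\ell\}+\frac2M\,d(z,z')\Big]\Big\},
\end{equation}
where $z'=(x',\xi')$. Clearly $x_i-2\ell\le Y_i\le x_i$. The metric and the set of typical
configurations are invariant under simultaneous translations of electron and field by
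vectors in $\Z^3$. This gives (\ref{cov}).

Only those $z'$ with $d(z,z')<M\ell$ can give a value below $x_i$, and they satisfy
$|x'-x|<1$. They have the form $(x',\xi-\as J_\gamma+\zeta)$. For $x$ in a bounded set,
whether such a point is typical depends on $\xi$ only through its restriction to a fixed
finite dimensional subspace of $\V$. So $Y_i$ depends only on $x$ and on finitely many
variables $\xi_j$. By (\ref{defY}) it has Lipschitz constant at most $3$ with respect to $d$.
The norm $\|J_\gamma\|_*$ is bounded by a ($\la$-dependent) multiple of $|\gamma|$, and any change
of the $\xi_j$ is produced by a functional of comparable norm. Hence $Y_i$ is also
Lipschitz in $(x,\xi_1,\dots,\xi_n)$ and is differentiable almost everywhere.

Let $z$ be a point of differentiability, and suppose that
\begin{equation}\label{slope}
Y_i(\tilde z)\le Y_i(z)+L\,d(z,\tilde z)\qquad\text{whenever }d(z,\tilde z)<\ell .
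\end{equation}
Take $\tilde z=(x+y,\xi-\as J_{[x,x+y]})$ with $y\to0$. This gives
$|\nabla_xY_i-\as f_{Y_i}(x)|\le L$. Take $\tilde z=(x,\xi+\zeta)$ with $\|\zeta\|_*\to0$. This
gives $\|\nabla f_{Y_i}\|_2^2\le8\pi L^2$. Thus $\D(Y_i)\le2L^2$ at $z$. In particular
$\D(Y_i)\le18$ almost everywhere, and $Y_i$ is admissible.

We claim that (\ref{slope}) holds with $L=2/M$ if $z$ is typical. In that case the choice
$z'=z$ shows that $Y_i(z)$ equals the infimum in (\ref{defY}). Let $z'$ attain the infimum
up to an error $\eta<\ell$. Then $\frac2Md(z,z')\le2\ell+\eta$, so Lemma \ref{typical}(b) gives
$x_i'>x_i-\ell$. If $d(z,\tilde z)<\ell$, then $x'_i>\tilde x_i-2\ell$ as well, and therefore
$$Y_i(\tilde z)\le x_i'+\frac2M\,d(\tilde z,z')\le Y_i(z)+\eta+\frac2M\,d(z,\tilde z).$$
Letting $\eta\to0$ proves the claim.

By Lemma \ref{typical}(a) we conclude that $(\Psi,\D(Y_i)\Psi)\le8M^{-2}+18M^{-2}$. Since
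$\D(q\cdot Y)\le|q|^2\sum_i\D(Y_i)$, the left side of (\ref{small}) is at most
$78M^{-2}|q|^2$. For large $\la$ this is less than $M^{-1}|q|^2$.
\end{proof}

\subsection{The energy-momentum relation}

Let $E(P)\le E(0)+\la$ and $0<\eta<1/2$. By (\ref{lip}) there is a normalized $\Psi\in\Q$ with
total momentum in the ball of radius $\eta$ around $P$ and with $T[\Psi]\le E(P)+2\eta$. This
state and all its translates are low energy states.

For an integer $n\ge1$ put
$$Y^{(n)}=n^{-3}\sum_{y\in n^{-1}\Z^3\cap[0,1)^3}
\big(e^{iy\cdot\mathbf P}Ye^{-iy\cdot\mathbf P}-y\big).$$
Its components are admissible, and it satisfies (\ref{cov}) for all $y\in n^{-1}\Z^3$.
Since $\D$ is convex, it also satisfies (\ref{small}). By (\ref{cov}) the state
$e^{\pm iq\cdot Y^{(n)}}\Psi$ has total momentum within distance $\eta$ of
$P\pm q+2\pi n\Z^3$. Recall that $E$ tends to infinity at infinity. For large $n$ the
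energy of this state is therefore at least $E(P\pm q)-\eta$. Lemma \ref{ims} now yields
$$E(P+q)+E(P-q)-2\eta\le2E(P)+4\eta+2\la^{-\delta}|q|^2 .$$
Letting $\eta\to0$ we obtain (\ref{conc}). Taking $P=0$ and using $E(q)=E(-q)$ gives
(\ref{E0}). \qed

\section{Proof of theorem \ref{bind}}

Let $\Psi$ be a low energy state and $Y$ as in Lemma \ref{posi}. We use the trial states
$$\Psi_y=\varphi(Y-y)\Psi=(2\pi)^{-3/2}\int\hat\varphi(q)\,e^{-iq\cdot y}\,e^{iq\cdot Y}\Psi\,dq,
\qquad y\in\R^3 .$$
They lie in $\Q$ by Lemma \ref{ims}, and $\int\|\Psi_y\|^2dy=1$. Since $\varphi$ is real,
$|\hat\varphi|^2$ is even. Plancherel's theorem for $\Q$-valued functions, together with
(\ref{imsf}) and (\ref{small}), gives
\begin{equation}\label{kin}
\int T[\Psi_y]\,dy=\int|\hat\varphi(q)|^2\,T[e^{iq\cdot Y}\Psi]\,dq
\le T[\Psi]+\la^{-\delta}\|\nabla\varphi\|_2^2 .
\end{equation}
The operators $x$ and $Y$ commute, so
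\begin{equation}\label{pot}
\int(\Psi_y,V(x-y)\Psi_y)\,dy=\Big(\Psi,\int V(u)\,\varphi(u+Y-x)^2du\ \Psi\Big).
\end{equation}
As $|Y-x|\le4\ell$, this is at most the supremum in (\ref{var}).

For every $y$ the operator $T+V(x-y)$ is unitarily equivalent to $T+V(x)$. Hence the sum
of the left sides of (\ref{kin}) and (\ref{pot}) is at least $\Sigma+e(V)$. Letting
$T[\Psi]\to\Sigma$ proves (\ref{var}).

For (a), fix $\varphi$ with $\int V\varphi^2=-2b<0$. For large $\la$, (\ref{var}) gives
$e(\beta V)\le\la^{-\delta}\|\nabla\varphi\|_2^2-\beta b$. This is negative for
$\beta\ge C_V\la^{-\delta}$, and the criterion of \cite{GLL} applies.

For (b), note that $e(V)\ge\inf V$. On the other hand
$\limsup_{\la\to\infty}e(V)\le\int V\varphi^2$ for every $\varphi$, and the right side can be made
arbitrarily close to $\inf V$.

For (c), recall that $\infspec(-\Delta-|x|^{-1})=-\frac14$. Choose a real normalized
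$\varphi_0\in C_0^\infty$ with $\|\nabla\varphi_0\|_2^2-\int|x|^{-1}\varphi_0^2<-\frac15$, and insert
$\varphi(x)=\rho^{-3/2}\varphi_0(x/\rho)$ with $\rho=\la^{-\delta}/Z$. We obtain
$$e(V)\le Z^2\la^\delta\Big(\|\nabla\varphi_0\|_2^2
-\inf_{|y|\le4\ell/\rho}\int\frac{\varphi_0(x+y)^2}{|x|}\,dx\Big).$$
Since $\delta<1/20$, we have $\ell/\rho\to0$, and (c) follows. \qed

\appendix

\section{Auxiliary Lemma on curves}

We prove Lemma \ref{curve}. Fix a curve $\gamma$ as in (iii) and write $J=J_\gamma$. We first
find a scale below which the net current carried by $\gamma$ has hardly any additional
length. Further down we find a scale on which this current is almost straight. The test
field is supported along it.

All sums over scales run over dyadic numbers. A dyadic cube of side $s$ is a set
$s(z+[0,1)^3)$ with $z\in\Z^3$. We write $U^\rho$ for the closed $\rho$-neighborhood of $U$ in
the maximum norm.

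\subsection{Fluxes}

Let $F_b^i$ be the surface measure on the square of side $b$ which is centered at $0$, is
normal to the unit vector $e_i$, and has its edges parallel to the axes. Let
$n_b^i(z)\in\Z$ be the signed number of crossings of $\gamma$ through this square translated
by $z$. It is defined for almost every $z$, and $\int\psi\,n_b^i=J(e_i\,\psi*F_b^i)$ for
continuous $\psi$. The net length of $\gamma$ in $U$ on scale $b$ is measured by
$$m_b(U)=b^{-2}\sum_{i=1}^3\int_U|n_b^i(z)|\,dz .$$
Since $\int n_b^i=b^2\int d\gamma_i$ and $\int|n_b^i|\le b^2\int|d\gamma_i|$, we have
\begin{equation}\label{mb}
\ell\le m_b(\R^3)\le\sqrt3\,|\gamma| .
\end{equation}

Fix $\psi\in C_0^\infty((0,1)^3)$ with $\psi\ge0$ and $\int\psi=1$. For a dyadic cube
$Q=z+[0,s)^3$ put $\psi_Q=s^{-3}\psi((\cdot-z)/s)$. With a dyadic constant $K\ge2$ let
$$\kappa_i(Q)=\int\psi_Q\,n^i_{Ks}=J\big(e_i\,\psi_Q*F^i_{Ks}\big),\qquad
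\kappa(Q)=\max_i|\kappa_i(Q)| .$$
We call $Q$ \emph{heavy} if $\kappa(Q)\ge1/2$. Let $W_s(U)$ be the sum of $s\kappa(Q)$ over the
heavy cubes of side $s$ which meet $U$. Because fluxes are integers, heavy cubes
account for all of the net length, in the following sense.

\begin{lem}\label{heavy}
For a suitable universal $K$, all measurable $U$ and all dyadic $a$,
$$\sum_{b\le a}(b/a)^{1/2}m_b(U)\le C\sum_{s\le a}(s/a)^{1/2}W_s(U^{4a})+Ca .$$
\end{lem}

\begin{proof}
Let $b=Ks$ and let $t\le s$ be dyadic. The difference $n_b^i(z\pm te_j)-n_b^i(z)$ is a signed
sum of at most $4b/t$ fluxes through squares of side $t$, whose positions relative to $z$
are fixed. For $j\ne i$ these squares fill two strips. For $j=i$ they form the sides of a
box of volume $b^2t$, and an additional term $\pm1$ occurs when the box contains an end
point of $\gamma$. We expand the coordinates of a vector $y$ with $|y|_\infty\le s$ in binary
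digits and use the continuity of translations in $L^1$. This gives
\begin{equation}\label{bv}
\int_U|n_b^i(z+y)-n_b^i(z)|\,dz\le Cb\sum_{t\le s}t\,m_t(U^{2b})+Cb^2s ,
\end{equation}
with $C$ independent of $K$.

For an integer $n$ and a real number $\kappa$ we have
$|n|\le2|n-\kappa|+|\kappa|\,{\bf 1}\{|\kappa|\ge1/2\}$. We apply this to $n=n_b^i(z)$ and
$\kappa=\kappa_i(Q)$, where $Q$ is the cube of side $s$ containing $z$. Here
$$|n_b^i(z)-\kappa_i(Q)|\le Cs^{-3}\int_{|y|_\infty\le s}|n_b^i(z+y)-n_b^i(z)|\,dy .$$
Integrating over $U$ and using (\ref{bv}) we get
\begin{equation}\label{rec}
m_b(U)\le3K^{-2}W_s(U)+CK^{-1}\sum_{t\le s}(t/s)\,m_t(U^{2b})+Cs .
\end{equation}

Now put $U_b=U^{4(a-b)}$ and $X=\sum_{b\le a}(b/a)^{1/2}m_b(U_b)$, which is finite by
(\ref{mb}). For $t\le b/K$ we have $(U_b)^{2b}\subset U_t$. We apply (\ref{rec}) to $U_b$,
multiply by $(b/a)^{1/2}$ and sum over $b$. The result is
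$$X\le C\sum_{s\le a}(s/a)^{1/2}W_s(U^{4a})+CK^{-1/2}X+Ca ,$$
with $C$ still independent of $K$. We fix $K$ so that $CK^{-1/2}\le1/2$.
\end{proof}

With $K$ fixed, the definition of $\kappa$ and (\ref{mb}) also give
\begin{equation}\label{Wup}
W_s(\R^3)\le C|\gamma|\le CM\ell .
\end{equation}

The next lemma is a variant of the deformation theorem of Federer and Fleming \cite{FF}.

\begin{lem}\label{latt}
Let $a$ be dyadic, let $U$ be measurable, and put $X=\sum_{b\le a}(b/a)m_b(U^a)$. There is a
finite family of paths on a cubic lattice of spacing $a$, all but at most one of them
closed, with the following properties. Their edges meeting $U$, counted with
multiplicity, have total length at most $X$. If $I(f)$ is the sum of the line integrals
of $f$ along these paths, then for all Lipschitz fields $f$ supported in $U$
\begin{equation}\label{flat}
|J(f)-I(f)|\le Ca\big(X\|\nabla f\|_\infty+\|f\|_\infty\big).
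\end{equation}
\end{lem}

\begin{proof}
Translate all dyadic grids by the same vector $z\in[0,a)^3$. For almost every $z$ the curve
$\gamma$ avoids the edges of all cubes and crosses their faces transversally. Let $I_b$ be
the line integral along the path which joins the centers of the cubes of side $b$
successively visited by $\gamma$. The net number $n_e$ of times this path traverses an edge
$e$ in direction $e_i$ is the value of $n_b^i$ at the midpoint of $e$. Let
$\mu_b=b\sum|n_e|$, summed over the edges with midpoint in $U^a$. The average of $\mu_b$
over $z$ is $m_b(U^a)$. We can therefore fix $z$ such that $\sum_{b\le a}(b/a)\mu_b\le X$.

Let $b<a$. For the center $c$ of a cube of side $b$ let $c_*$ be the center of its parent.
For adjacent centers $c,c'$ consider the integral of $f$ around the quadrilateral
$c,c',c'_*,c_*$. It is antisymmetric in $c$ and $c'$, it is bounded by
$Cb^2\|\nabla f\|_\infty$, and it vanishes unless the midpoint of $[c,c']$ lies in $U^a$. Its
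sum along the path is $I_b(f)-I_{2b}(f)$ plus two end terms. By antisymmetry only the net
numbers $n_e$ enter this sum. Hence
$$|I_b(f)-I_{2b}(f)|\le Cb\big(\mu_b\|\nabla f\|_\infty+\|f\|_\infty\big).$$
Since $I_b(f)\to J(f)$ as $b\to0$, summation proves (\ref{flat}) for $I=I_a$.

Finally, the numbers $n_e$ on scale $a$ form an integer flow with at most one source and
one sink, each of strength one. Such a flow is a sum of closed paths and at most one open
path, which together traverse each edge exactly $|n_e|$ times.
\end{proof}

\subsection{Choice of the scale}

We use two parameters. The first is a universal integer $m$, fixed in the next subsection.
Until then $C$ does not depend on $m$, and we write $C_m$ for constants which do. The
second is a large dyadic number $D\le C\eps^{-1}\log(2/\eps)$, fixed in the last subsection.
Put
$$n=D^3,\qquad G_0=D^{2n+2},\qquad\nu=100\,\delta .$$
Then $\log G_0\le C\eps^{-4}$. By choosing $c$ in $\delta=c\eps^4$ small we can therefore make
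$\nu\log G_0$ smaller than any given constant depending on $m$. In particular we assume
$(2m+2)\nu\le1$ and $\nu\le1/8$. Let $b_0$ be the largest dyadic number not exceeding
$\la^{-19/20}$.

Consider nonempty sets $S$ of heavy cubes with a common side $b\le b_0$. For large $\la$ all
such cubes lie in $[-2,2]^3$. Let $N(S)$ be the number of dyadic cubes of side at most $1$
which contain a cube of $S$. It measures the information needed to specify $S$. Define
$$w(S)=\sum_{Q\in S}b\,\kappa(Q),\qquad\eta(S)=1+\frac{b\,N(S)}{w(S)},\qquad
\Phi(S)=w(S)\Big(\frac b{\eta(S)^{2m+2}}\Big)^\nu .$$
Note that
\begin{equation}\label{card}
\#S\le2w(S)/b .
\end{equation}
By (\ref{Wup}), $\Phi(S)\le CM\ell b^\nu$, and there are finitely many sets $S$ for each $b$.
Hence $\Phi$ has a maximum, provided there is a heavy cube at all.

Lemma \ref{heavy} with $U=\R^3$ and $a=b_0$, combined with (\ref{mb}), gives an $s\le b_0$ with
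$W_s(\R^3)\ge c\ell(b_0/s)^{1/4}$. For the set of all heavy cubes of side $s$, (\ref{card})
gives $\eta\le C\log(1/s)$. Thus, for large $\la$,
\begin{equation}\label{Phi}
\max\Phi\ge\frac{c\ell\,(b_0/s)^{1/4}s^\nu}{\log(1/s)}
\ge\frac{c\ell\,b_0^\nu}{\log\la}\ge\frac{2\ell\,b_0^\nu}M .
\end{equation}

From now on $S$ is a maximizer, $b$ is the side of its cubes, and $\eta=\eta(S)$. Let $w$ and
$G$ be the dyadic numbers with
$$w\le w(S)<2w,\qquad G_0\eta\le G<2G_0\eta,$$
and put $a=bG^{-m-1}$. From (\ref{Phi}) and (\ref{Wup}) we get $w(S)\ge2\ell/M$ and
$$b\,\eta^{-2m-2}\ge b_0(CM^2)^{-1/\nu}=C^{-1/\nu}b_0\la^{-1/50}.$$
For large $\la$ it follows that
\begin{equation}\label{scales}
\ell/M\le w\le1,\qquad\la^{-49/50}\le a\le b\le b_0\le w .
\end{equation}

Let $U$ be the $(K+1)b$-neighborhood of the union of the cubes in $S$. We claim that
\begin{equation}\label{doub}
W_s(U^{5a})\le2w(S)\,(a/s)^{1/4}\qquad(s\le a).
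\end{equation}
Let $S'$ be the set of heavy cubes of side $s$ which meet $U^{5a}$, so that
$w(S')=W_s(U^{5a})$. We may assume $w(S')\ge w(S)$. Put $t=b/s$ and note that $t\ge G\ge\eta$.

A dyadic cube of side at least $b$ which contains a cube of $S'$ lies within $C$ side
lengths of a dyadic cube of the same size which contains a cube of $S$. There are
$\log_2t$ smaller sizes to consider. Therefore $N(S')\le CN(S)+\#S'\log_2t$, and by
(\ref{card})
$$\eta(S')\le1+C\eta/t+2\log_2t\le C\log t .$$
In particular $\eta(S')^{2m+2}\le C_mt$. We use $\Phi(S')\le\Phi(S)$ and
$t\le(a/s)(2G_0\eta)^{m+1}$ to obtain
$$\frac{w(S')}{w(S)}\le\big(C_mt^2\eta^{-2m-2}\big)^\nu
\le\big(C_m(2G_0)^{2m+2}\big)^\nu(a/s)^{2\nu}.$$
Since $\nu\log G_0$ is small and $\nu\le1/8$, this proves (\ref{doub}).

\subsection{The test field}

For $Q\in S$ choose an index $i(Q)$ with $|\kappa_{i(Q)}(Q)|=\kappa(Q)$, and put
$$u=b\sum_{Q\in S}\pm\,e_{i(Q)}\,\psi_Q*F^{i(Q)}_{Kb},$$
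with the signs chosen so that $J(u)=w(S)$. The supports of the terms have bounded overlap.
Hence $|u|\le C$ and $|\nabla u|\le C/b$. The support of $u$ has distance at least $b$ from
the complement of $U$.

Apply Lemma \ref{latt} to $U$ and $a$. By Lemma \ref{heavy} and (\ref{doub}),
\begin{equation}\label{X}
X\le Cw .
\end{equation}
Delete from the lattice paths all edges which do not meet $U$. Of the resulting connected
portions of the paths keep those which meet $\supp u$, and call them \emph{arcs}. Their total
length is at most $Cw$. With at most one exception, an arc is closed or has length at
least $b$.

The $m$ intervals $[bG^{-k-1},bG^{-k})$, $k=1,\dots,m$, are disjoint. For one of them, which we
write as $[\lambda/G,\lambda)$, the arcs with length in this interval have total length at
most $Cw/m$. We call these arcs \emph{medium}. The others are \emph{short} or \emph{long}.

We now look for a scale on which the long arcs are almost straight. The argument is the
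square function estimate familiar from \cite{J}. Put $s_j=\lambda D^j/G$ for
$j=1,\dots,n+1$. Parametrize each long arc by arc length, and discard a final part of
length less than $s_{n+1}$ so that the remaining length is a multiple of $s_{n+1}$. Since
$s_{n+1}\le\lambda/D$, the discarded parts have total length at most $Cw/D$.

Let $\pi_j$ be the piecewise linear interpolation of the remaining parts at the multiples
of $s_j$. The derivative $\pi_j'$ is the average of the unit tangent over intervals of
length $s_j$. The differences $\pi'_j-\pi'_{j+1}$ are therefore orthogonal in $L^2$, and for
some $j\le n$
\begin{equation}\label{sq}
\int|\pi_j'-\pi_{j+1}'|^2\le Cw/n ,
\end{equation}
where the integral includes all long arcs. We put $r=s_j$. Then
\begin{equation}\label{r}
Da\le D\lambda/G\le r\le\lambda D^n/G\le bD^n/G^2 ,
\end{equation}
so by (\ref{scales}) the pair $r,w$ lies in the range (\ref{range}).

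The vertices of $\pi_{j+1}$ cut the long arcs into pieces of length $Dr$. Call a piece
\emph{straight} if it contributes at most $r/D$ to (\ref{sq}). The other pieces have total
length at most $CwD^2/n=Cw/D$. On a straight piece Schwarz's inequality gives
$|\pi_j-\pi_{j+1}|\le r$, and the arc is everywhere within distance $r$ of $\pi_j$.

Move each vertex of $\pi_{j+1}$ to a nearest point of $r\Z^3$, and let $\Gamma$ be the union of
the resulting polygons. Then every straight piece lies within distance $3r$ of $\Gamma$. Our
test field is
$$f(y)=u(y)\,\min\Big\{1,\big(4-r^{-1}\dist(y,\Gamma)\big)_+\Big\}.$$
The set $\Gamma$ consists of at most $Cw/(Dr)$ segments of length at most $CDr$. Hence $f$ has
property (i).

It remains to estimate $J(f)$. By (\ref{flat}), (\ref{X}) and $a\le r/D$, both $|J(u)-I(u)|$
and $|J(f)-I(f)|$ are at most $Cw/D$. The quantity $I(u-f)$ is a sum over the arcs.
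\begin{enumerate}
\item[(1)] The field $u-f$ vanishes on straight pieces, so the long arcs contribute at most
$Cw/D$.
\item[(2)] The medium arcs contribute at most $Cw/m$.
\item[(3)] A short arc has length $L\le r/D$. If it is closed, it contributes at most
$L^2\|\nabla(u-f)\|_\infty\le CL/D$. At most one short arc is not closed, and it contributes
at most $Cr/D$. Together the short arcs contribute at most $Cw/D$.
\end{enumerate}
Consequently $J(f)\ge w(1-C/m-C/D)$. We fix $m$, and a universal lower bound for $D$, such
that $J(f)\ge w/2$. This is (iii).

\subsection{Counting the test fields}

Let $\Tt(r,w)$ be the set of all fields $f$ which arise in this way, with the given values
of $r$ and $w$, from some curve as in (iii). Such a field is determined by the following
data.

\emph{The numbers $b$, $G$, $\lambda$.} By (\ref{scales}) there are at most $C\log^2\la$
possibilities.

\emph{The set $S$, with the indices $i(Q)$ and the signs.} By (\ref{r}),
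$$N(S)\le\frac{2w\eta}b\le\frac{2wG}{G_0b}\le\frac{2w}{Dr}.$$
The cubes counted by $N(S)$ form trees whose roots are among the $64$ unit cubes of
$[-2,2)^3$. Each cube has $2^8$ possible sets of children, and each cube of $S$ has $6$ choices
of index and sign. This gives at most $\exp(Cw/(Dr))$ possibilities.

\emph{The initial points of the polygons in $\Gamma$.} There are at most
$\mathsf p=\lceil Cw/\lambda\rceil$ of them. They lie in $r\Z^3\cap U^{2r}$, and by (\ref{card})
this set has at most $\mathsf v=\lceil Cwb^2/r^3\rceil$ points. We have
$\mathsf v/\mathsf p\le C(b/r)^3\le CG^{3m+3}$. The logarithm of the number of possibilities is
therefore at most
$$\log\binom{\mathsf v+\mathsf p}{\mathsf p}\le C\mathsf p\log G
\le C\,\frac wr\,\frac{D^n\log G}G\le\frac{Cw}{Dr}.$$
Here we used (\ref{r}) and $G^{-1}\log G\le G_0^{-1/2}=D^{-n-1}$.

\emph{The segments of the polygons.} There are at most $Cw/(Dr)$ segments. We list them in
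order. For each we record its increment, which takes at most $CD^3$ values, and whether it
is the last segment of its polygon.

Altogether
$$\log\#\Tt(r,w)\le C\,\frac{\log D}D\,\frac wr+C\log\log\la .$$
We choose $D\le C\eps^{-1}\log(2/\eps)$ so that the first term is at most $\eps w/2r$. Since
$w/r\ge\la^{4/5}$, the second term is also at most $\eps w/2r$ for large $\la$. This proves (ii)
and completes the proof of Lemma \ref{curve}. \qed

\begin{thebibliography}{BCFS}

\bibitem[AB]{AB} M. Aizenman and A. Burchard, {\it H\"older regularity and dimension
bounds for random curves}, Duke Math. J. {\bf 99} (1999), 419--453.

\bibitem[ACHZ]{ACHZ} E. Arias-Castro, E. J. Cand\`es, H. Helgason, and O. Zeitouni,
{\it Searching for a trail of evidence in a maze}, Ann. Statist. {\bf 36} (2008), 1726--1757.

\bibitem[BCFS]{BCFS} V. Bach, T. Chen, J. Fr\"ohlich, and I. M. Sigal, {\it The renormalized
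electron mass in non-relativistic quantum electrodynamics}, J. Funct. Anal. {\bf 243} (2007),
426--535.

\bibitem[BH]{BH} V. Bach and A. Hach, {\it On the ultraviolet limit of the Pauli-Fierz
Hamiltonian in the Lieb-Loss model}, arXiv:2004.06494.

\bibitem[BLV]{BLV} J.-M. Barbaroux, H. Linde, and S. Vugalter, {\it Quantitative estimates on
the enhanced binding for the Pauli-Fierz operator}, arXiv:math-ph/0508025.

\bibitem[BV]{BV} R. D. Benguria and S. Vugalter, {\it Binding threshold for the Pauli-Fierz
operator}, arXiv:math-ph/0409036.

\bibitem[CH]{CH} I. Catto and C. Hainzl, {\it Self-energy of one electron in non-relativistic
QED}, J. Funct. Anal. {\bf 207} (2004), 68--110.

\bibitem[Ch]{Ch} S. Chatterjee, {\it An error bound in the Sudakov-Fernique inequality},
arXiv:math/0510424.

\bibitem[CVV]{CVV} T. Chen, V. Vougalter, and S. A. Vugalter, {\it The increase of binding
energy and enhanced binding in non-relativistic QED}, arXiv:math-ph/0209062.

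\bibitem[FF]{FF} H. Federer and W. H. Fleming, {\it Normal and integral currents}, Ann. of
Math. {\bf 72} (1960), 458--520.

\bibitem[Fu1]{Fu1} S. Futakuchi, {\it The sharp leading asymptotics of the self-energy of the
spinless Pauli-Fierz model}, arXiv:2610.34122.

\bibitem[Fu2]{Fu2} S. Futakuchi, {\it The effective mass of the Pauli-Fierz electron: a
cutoff-independent lower bound and the breakdown of mass renormalization}, arXiv:2610.34125.

\bibitem[GLL]{GLL} M. Griesemer, E. H. Lieb, and M. Loss, {\it Ground states in
non-relativistic quantum electrodynamics}, Invent. Math. {\bf 145} (2001), 557--595.

\bibitem[HVV]{HVV} C. Hainzl, V. Vougalter, and S. A. Vugalter, {\it Enhanced binding in
non-relativistic QED}, Commun. Math. Phys. {\bf 233} (2003), 13--26.

\bibitem[HI]{HI} F. Hiroshima and K. R. Ito, {\it Effective mass of nonrelativistic quantum
electrodynamics}, mp\_arc 05-439.

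\bibitem[HS1]{HS1} F. Hiroshima and H. Spohn, {\it Enhanced binding through coupling to a
quantum field}, Ann. Henri Poincar\'e {\bf 2} (2001), 1159--1187.

\bibitem[HS2]{HS2} F. Hiroshima and H. Spohn, {\it Mass renormalization in nonrelativistic
quantum electrodynamics}, J. Math. Phys. {\bf 46} (2005), 042302.

\bibitem[J]{J} P. W. Jones, {\it Rectifiable sets and the traveling salesman problem},
Invent. Math. {\bf 102} (1990), 1--15.

\bibitem[KV]{KV} C. Kipnis and S. R. S. Varadhan, {\it Central limit theorem for additive
functionals of reversible Markov processes and applications to simple exclusions},
Commun. Math. Phys. {\bf 104} (1986), 1--19.

\bibitem[KM]{KM} M. K\"onenberg and O. Matte, {\it On enhanced binding and related effects in
the non- and semi-relativistic Pauli-Fierz models}, arXiv:1207.5638.

\bibitem[LL1]{LL1} E. H. Lieb and M. Loss, {\it Self-energy of electrons in non-perturbative
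QED}, arXiv:math-ph/9908020.

\bibitem[LL2]{LL2} E. H. Lieb and M. Loss, {\it A bound on binding energies and mass
renormalization in models of quantum electrodynamics}, J. Stat. Phys. {\bf 108} (2002),
1057--1069.

\bibitem[LS]{LS} E. H. Lieb and R. Seiringer, {\it Divergence of the effective mass of a
polaron in the strong coupling limit}, J. Stat. Phys. {\bf 180} (2020), 23--33.

\bibitem[LMS]{LMS} M. Loss, T. Miyao, and H. Spohn, {\it Lowest energy states in
nonrelativistic QED: atoms and ions in motion}, J. Funct. Anal. {\bf 243} (2007), 353--393.

\bibitem[Sp]{Sp} H. Spohn, {\it Dynamics of Charged Particles and Their Radiation Field},
Cambridge University Press, 2004.

\end{thebibliography}

\end{document}
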